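\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\title[Random generation in the Nottingham group]{Open subgroups and random generation in the Nottingham group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Nott}{\mathcal{N}}
\newcommand{\D}{\mathfrak{d}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\sleq}{\leqslant}
\newcommand{\sgeq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{claim}{Claim}

\begin{document}

\begin{abstract}
In a compact open subgroup of a simply connected semisimple group over a local field, two random elements almost surely generate an open subgroup [Barnea--Larsen]. A. Shalev asks whether the same is true in the Nottingham group. We prove that it is, over every finite field, and that one of the two elements may be any prescribed element of infinite order. The proof rests on a criterion which recognizes the open subgroups of the Nottingham group by their invariant subfields and their invariant spaces of differential operators.
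\end{abstract}

\maketitle

\section{Introduction}
This paper settles a problem of Shalev \cite[Problem 20]{Sh00}: Do two Haar random elements of the Nottingham group almost surely generate an open subgroup? The \emph{Nottingham group} $\Nott$ over a finite field $k$ of characteristic $p$ is the pro-$p$ group of continuous $k$-automorphisms $g$ of $E:=k((t))$ with $g(t)\equiv t \bmod t^2$. B. Klopsch, M. Vannacci, and D. Veronelli \cite{KVV26} have recently recalled the problem as long-standing and open.

For compact open subgroups of simply connected semisimple groups over local fields, the corresponding statement is a theorem of Y. Barnea and M. Larsen \cite{BL04}, who use R. Pink's description of the Zariski dense compact subgroups \cite{P98}. In the Nottingham group, B. Szegedy \cite{Sz05} showed that random elements almost surely generate an abstract free group. This leaves open what its closure is, and the possibilities are many: R. Camina \cite{C97} embedded every countably based pro-$p$ group in $\Nott$.

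We isolate two obstructions to openness. The group $\Nott$ acts on the space $\D$ of differential operators of order at most one over $E$; the action is defined in Section \ref{sec:prelim}. For a closed subgroup $H\sleq \Nott$, consider the following conditions.
\begin{enumerate}[(A)]
\item Every $H$-invariant $E^{p^2}$-subspace of $\D$ is invariant under some open subgroup of $\Nott$.
\item Every $H$-invariant proper closed subfield of $E$ is contained in $E^p$.
\end{enumerate}
Here $E^p$ and $E^{p^2}$ are the subfields of $p$-th and $p^2$-th powers. Counting fixed points in finite quotients shows that these conditions rarely fail.

\begin{thm}
If $x\in \Nott$ has infinite order, then $\ol{\langle x,y\rangle}$ satisfies (A) and (B) for almost every $y\in\Nott$.
\end{thm}

Most of our work goes into showing that there is no other obstruction.

\begin{thm}
An infinite closed subgroup of $\Nott$ is open if and only if it satisfies (A) and (B).
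\end{thm}

\noindent The shape of this criterion is borrowed from Pink's theorem. Condition (A) takes the place of Zariski density, and (B) takes the place of a condition on the field of traces. The two theorems together give the solution, with no restriction on $k$ or $p$.

\begin{thm}
If $x\in\Nott$ has infinite order, then the set of $y\in\Nott$ for which $\ol{\langle x,y\rangle}$ is open is itself open, dense, and co-null.
\end{thm}

\begin{thm}
Two independent Haar random elements of the Nottingham group over a finite field generate an open subgroup with probability one.
\end{thm}

\section{Preliminaries}\label{sec:prelim}
Throughout, $q:=|k|$, $v$ is the valuation of $E$, $\partial:=d/dt$, and $F:=E^{p^2}$. The kernel of $\partial$ is $E^p$. The word \emph{subspace} means $F$-subspace unless another field is named. The normalized Haar measure on $\Nott$ is $\mu$, and $[g,h]:=ghg^{-1}h^{-1}$.

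Suppose $T$ is an additive operator on an abelian group with a valuation. The \emph{order} $\nu(T)$ is the infimum of the amounts by which $T$ raises the valuation of a non-zero element. We write $O(n)$ for an operator of order at least $n$, or for an element of valuation at least $n$. Note that $\nu(TT')\sgeq\nu(T)+\nu(T')$.

\subsection{The Nottingham group}
Let $h\in\Nott$ with $h(t)=t+f$. The \emph{depth} of $h$ is $D(h):=v(f)-1$, and the subgroups $N_n:=\{h\;|\;D(h)\sgeq n\}$ are open and normal. Taylor's formula reads
\begin{equation}\label{taylor}
h=\sum_{i\sgeq 0}f^i\partial^{(i)},\qquad\text{where }\ \partial^{(i)}t^j=\binom{j}{i}t^{j-i}.
\end{equation}
For $h\in N_n$ the $i$-th term is $O(in)$, so $h=1+f\partial+O(2n)$ as an operator on $E$. The chain rule gives $g\partial g^{-1}=(\partial g(t))^{-1}\partial$. It follows that $h\mapsto f$ induces an isomorphism
\begin{equation}\label{Mn}
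N_n/N_{2n}\simeq M_n:=t^{n+1}k[[t]]/t^{2n+1}k[[t]],
\end{equation}
under which conjugation by $g\in\Nott$ becomes $f\mapsto g(f)/\partial g(t)$. This action is semilinear over $k[[t]]$.

Every infinite closed subfield $K$ of $E$ is a local field. It thus has the form $k'((s))$ with $k'\subseteq k$ and $v(s)>0$, and $[E:K]=[k:k']\,v(s)$ is finite. In particular, an element of $\Nott$ of infinite order has fixed field $k$.

We shall use the following bound on the measure of a conjugacy class.

\begin{fact}[{\cite[Lemma 3.1]{W16}}]\label{centralizer}
If the conjugacy class of an element $h$ of a profinite group $U$ has normalized Haar measure $\epsilon>0$, then $|C_{U/N}(hN)|\sleq 1/\epsilon$ for every open normal subgroup $N$ of $U$.
\end{fact}

\subsection{Differential operators}
Let $\D:=\{f\partial+b\;|\;f,b\in E\}$, viewed as a set of operators on $E$. These operators commute with $E^p$ and form a Lie algebra over $E^p$. Evaluating at $1$ and $t$ shows
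\[
\nu(f\partial+b)=\min\{v(f)-1,\,v(b)\},
\]
and we use $\nu$ as the valuation of $\D$. The space $\D$ has finite dimension over $F$, so its subspaces are closed.

We attach to $h\in\Nott$, with $h(t)=t+f$, a unit $u_h$ and an element $\sigma(h)$ of a Lie subalgebra $\g$ of $\D$.
\begin{itemize}
\item If $p$ is odd, then $\g:=E\partial$, $u_h:=1$, and $\sigma(h):=f\partial$.
\item If $p=2$, then $\g:=E^2\partial+E$. Write $f=a_h+t\beta_h^2$ with $a_h\in E^2$ and $\beta_h\in E$, and put $u_h:=1+\beta_h$ and $\sigma(h):=a_h\partial+\beta_h$.
\end{itemize}
When $p=2$, we have $\partial E=E^2$, $u_h^2=\partial h(t)$, and
\begin{equation}\label{depth2}
D(h)=\min\{v(a_h)-1,\,2v(\beta_h)\}.
\end{equation}
In both cases $u_{gh}=u_g\,g(u_h)$, so $\rho(g):=u_g^{-1}g$ defines a representation of $\Nott$ on $E$ which preserves $v$. We let $\Nott$ act on $\D$ by
\[
g.\xi:=\rho(g)\,\xi\,\rho(g)^{-1}.
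\]
Explicitly,
\begin{equation}\label{action}
g.(f\partial+b)=\frac{g(f)}{\partial g(t)}\Big(\partial+\frac{\partial u_g}{u_g}\Big)+g(b).
\end{equation}
This action is continuous and semilinear, and it preserves $\nu$ and $\g$. Put
\[
\g_i:=\{\xi\in\g\;|\;\nu(\xi)\sgeq i\}\quad\text{and}\quad G_n:=\{h\in\Nott\;|\;\rho(h)=1+O(n)\}
\]
for $i\in\mathbb{Z}$ and $n\sgeq1$. Each $G_n$ is a normal subgroup of $\Nott$.

\begin{lem}\label{calculus}
The map $\sigma$ sends $G_n$ bijectively onto $\g_n$. The $G_n$ form a basis of open subgroups at $1$, and $G_1=\Nott$. For $h,h'\in G_n$ and $g\in\Nott$, the following hold:
\begin{enumerate}
\item $\rho(h)=1+\sigma(h)+O(2n)$.
\item $\sigma(hh')=\sigma(h)+\sigma(h')+O(2n)$ and $\sigma(ghg^{-1})=g.\sigma(h)+O(2n)$.
\item $\sigma([h,h'])=[\sigma(h),\sigma(h')]+O(3n)$.
\item As an operator on $\D$, $h-1=\ad\sigma(h)+O(2n)$.
\end{enumerate}
\end{lem}
\begin{proof}
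By its definition, $\sigma$ is a homeomorphism of $\Nott$ onto $\g_1$. Take $h\neq1$ and put $m:=\nu(\sigma(h))$. Then $D(h)\sgeq m$, so $h=1+f\partial+O(2m)$. If $p=2$, we also have $u_h^{-1}=1+\beta_h+O(2m)$ and $t\beta_h^2\partial=O(2m)$. In both cases $\rho(h)=1+\sigma(h)+O(2m)$, so $\rho(h)-1$ has order exactly $m$. This proves the opening assertions and (1), and (2) follows from (1). For (3) and (4), substitute (1) into
\begin{equation}\label{comm}
\rho([h,h'])-1=\big(\rho(h)\rho(h')-\rho(h')\rho(h)\big)\rho(h'h)^{-1}
\end{equation}
and into $h.\xi-\xi=[\rho(h)-1,\xi]\,\rho(h)^{-1}$.
\end{proof}

A subset of $\g$ \emph{covers layer $i$} if it meets every coset of $\g_{i+1}$ in $\g_i$. A subgroup $H\sleq\Nott$ covers layer $i\sgeq 1$ if $\sigma(H)$ does. By Lemma \ref{calculus}, this means $(H\cap G_i)G_{i+1}=G_i$. Thus a closed subgroup which covers all sufficiently large layers is open.

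Two classical results are needed in odd characteristic.

\begin{fact}[see {\cite[Chapter 4]{SF88}}]\label{witt}
If $\Omega$ is a field of characteristic $p\sgeq3$, then the Witt algebra $\operatorname{Der}_\Omega(\Omega[X]/(X^p))$ is a simple Lie algebra.
\end{fact}

\noindent For odd $p$, the $E^p$-algebra $\g=\operatorname{Der}_{E^p}(E)$ becomes the Witt algebra over an algebraic closure of $E^p$. It is therefore simple, and its adjoint module is absolutely irreducible. By Burnside's theorem, the non-empty products of operators $\ad\xi$ span $\operatorname{End}_{E^p}(\g)$ over $E^p$.

\begin{fact}[Razmyslov \cite{R73}]\label{central}
For each $d$, there is a multilinear non-commutative polynomial over $\Fp$ whose values on $d\times d$ matrices, over any field of characteristic $p$, are scalar and not all zero.
\end{fact}

\section{Invariant subspaces and subfields}
We begin with the probabilistic half of the argument. Condition (A) is dealt with by a finiteness statement.

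\begin{lem}\label{finite}
An element $x\in\Nott$ of infinite order leaves only finitely many subspaces of $\D$ invariant.
\end{lem}
\begin{proof}
An invariant subspace of dimension $d$ is determined by an invariant line in $\bigwedge_F^d\D$, on which $x$ acts semilinearly. An invariant line is a simple module for the twisted group ring of $\langle x\rangle$ over $F$. The sum of all invariant lines is thus a direct sum $L_1\oplus\dots\oplus L_r$ of invariant lines, and every invariant line is the image of a module homomorphism from some $L_i$ to this sum. The endomorphism ring of $L_i$ is the fixed field of $x$ in $F$, which is $k$. Hence there are at most $q$ homomorphisms $L_i\to L_j$ for each $i$ and $j$, and there are finitely many invariant lines.
\end{proof}

Call a closed subfield $K$ of $E$ \emph{special} if $K\neq E$ and $K\not\subseteq E^p$. Condition (B) says that no special subfield is $H$-invariant.

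\begin{lem}\label{special}
The special subfields fall into countably many $\Nott$-orbits, and none of them is invariant under an open subgroup of $\Nott$.
\end{lem}
\begin{proof}
A special subfield has the form $K=k'((s))$ with $v(s)>0$ and $\partial s\neq0$. If $v(b)$ is large, Hensel's lemma solves $\sum_{i\sgeq1}f^i\partial^{(i)}s=b$ with $v(f)=v(b)-v(\partial s)$. In view of \eqref{taylor}, the orbit of $s$ under each $N_n$ is a neighbourhood of $s$ in $E$. The possible $s$ thus fall into countably many $\Nott$-orbits. Moreover, if $K$ were invariant under some $N_n$, it would be an open subfield of $E$ and so equal to $E$.
\end{proof}

\begin{lem}\label{fixed null}
Suppose $x\in\Nott$ has infinite order and $L$ is the stabilizer in $\Nott$ of a special subfield. Then $Z:=\{g\in\Nott\;|\;x\in gLg^{-1}\}$ is null.
\end{lem}
\begin{proof}
Let $K=k'((s))$ be the subfield. We bound two subgroups of the group $M_n$ of \eqref{Mn}, which has order $q^n$.

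The first is the image $L_n$ of $L\cap N_n$. If $h\in L\cap N_n$ and $h(t)=t+f$, then $h(s)-s$ lies in $K\cap t^{n+1}k[[t]]$ and is congruent to $f\partial s$ modulo $t^{2n+1}$. Since $[E:K]\sgeq2$, the image of $K\cap t^{n+1}k[[t]]$ in $M_n$ has at most $|k'|^{n/v(s)+1}\sleq q^{n/2+1}$ elements. Multiplication by $\partial s$ on $M_n$ has a kernel of order at most $q^{v(\partial s)}$, so
\[
|L_n|\sleq q^{n/2+1+v(\partial s)}.
\]

The second is the group $C_n$ of fixed points of $x$. Suppose $c_0+tc_1+t^2c_2=0$ with $c_0,c_1,c_2\in C_n$. Applying $x^i$ gives $c_0+x^i(t)c_1+x^i(t)^2c_2=0$ for $i=0,1,2$. So the $c_j$ are killed by the Vandermonde determinant $\Delta\neq0$ of $t,x(t),x^2(t)$. The additive map $C_n^3\to M_n$ in question thus has a kernel of order at most $q^{3v(\Delta)}$, and
\[
|C_n|\sleq q^{n/3+v(\Delta)}.
\]

Now take $g\in Z$ and put $x_1:=g^{-1}xg\in L$. If $h\in N_n$ and $gh\in Z$, then $x_1^{-1}h^{-1}x_1h\in L\cap N_n$. The image of $h$ in $M_n$ therefore lies in the preimage of $L_n$ under $1-x_1^{-1}$. The kernel of this endomorphism has order $|C_n|$, so
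\[
\mu(Z\cap gN_n)\sleq |L_n||C_n|q^{-n}\mu(N_n)\sleq cq^{-n/6}\mu(N_n),
\]
with $c$ independent of $g$ and $n$. Summing over the cosets of $N_n$ which meet $Z$ gives $\mu(Z)\sleq cq^{-n/6}$ for all $n$.
\end{proof}

\begin{thm}\label{generic}
If $x\in \Nott$ has infinite order, then $\ol{\langle x,y\rangle}$ satisfies (A) and (B) for almost every $y\in\Nott$.
\end{thm}
\begin{proof}
If (A) fails, then $y$ lies in the stabilizer of an $x$-invariant subspace, and this stabilizer is not open. A closed subgroup which is not open is null, and Lemma \ref{finite} leaves only finitely many to consider.

If (B) fails, then $x$ and $y$ lie in a common conjugate of one of countably many stabilizers $L$, by Lemma \ref{special}. Fix such an $L$, let $Z$ be as in Lemma \ref{fixed null}, and put $B:=\bigcup_{g\in Z}gLg^{-1}$. The sets $Z$ and $B$ are compact, and $ZL=Z$. So $ZN_n$ is a union of $\mu(ZN_n)/\mu(LN_n)$ left cosets of $LN_n$, and $B$ is covered by that many conjugates of $LN_n$. Hence $\mu(B)\sleq\mu(ZN_n)$, which tends to $\mu(Z)=0$.
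\end{proof}

\section{Rescaled limits}
In this section, we magnify a closed subgroup $H\sleq\Nott$ near the identity and obtain additive subgroups of $\g$.

Fix a non-principal ultrafilter on $\mathbb{N}$. Limits in $j$ are taken along this ultrafilter, and ``most $j$'' refers to it. Every bounded sequence in $E$ or $\D$ then has a limit. For operators $T_j$ and $T$, the notation $T_j=t^{n_j}(T+o(1))$ means that the order of $t^{-n_j}T_j-T$ tends to infinity.

A \emph{scale} is a sequence $\n=(n_j)$ of multiples of $p^2$ tending to infinity. Define
\[
X_{\n}:=\big\{\xi\in\g\;\big|\;\xi=\lim t^{-n_j}\sigma(h_j)\text{ for some }h_j\in H\big\}.
\]
For $g\in\Nott$, let $\chi(g):=\lim\,(g(t)/t)^{n_j}$, which lies in $F\cap(1+tk[[t]])$. For $z=\sum a_gg$ in the group ring $\Fp[H]$, define an operator on $\D$ by
\[
z_\n:=\lim t^{-n_j}z\,t^{n_j}=\sum a_g\chi(g)g.
\]
Conjugation by $t^{n_j}$ preserves orders and fixes $F$-linear operators. Hence, on any $\Nott$-invariant subspace of $\D$ or quotient of such subspaces,
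\begin{equation}\label{twist}
z=T+O(\ell)\text{ with $T$ linear over $F$}\quad\Longrightarrow\quad z_\n=T+O(\ell).
\end{equation}

\begin{lem}\label{limits}
Let $\n$ be a scale.
\begin{enumerate}
\item $X_\n$ is an additive subgroup of $\g$, and $z_\n X_\n\subseteq X_\n$ for all $z\in\Fp[H]$. In particular, the span $FX_\n$ is $H$-invariant.
\item $[X_\n,X_\n]\subseteq X_{2\n}$.
\item $X_\n$ covers layer $i$ if and only if $H$ covers layer $n_j+i$ for most $j$.
\end{enumerate}
\end{lem}
\begin{proof}
If $t^{-n_j}\sigma(h_j)$ converges, then there is $C$ with $h_j\in G_{n_j-C}$ for most $j$. The error terms in Lemma \ref{calculus}(2) vanish in the limit after division by $t^{n_j}$, and that in Lemma \ref{calculus}(3) vanishes after division by $t^{2n_j}$. This gives (1) and (2). Statement (3) holds because the cosets of $\g_{i+1}$ in $\g_i$ are compact, open, and finite in number.
\end{proof}

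If $H$ is infinite, we may take $h_j\in H\setminus\{1\}$ tending to $1$ and a scale with $0\sleq\nu(\sigma(h_j))-n_j<p^2$. Then
\begin{equation}\label{nonzero}
0\neq\lim t^{-n_j}\sigma(h_j)\in X_\n.
\end{equation}

\subsection{A quotient of $\g$}
Put $V:=\g$ if $p$ is odd and $V:=\g/E^2$ if $p=2$. We give $V$ the quotient valuation, denote images in $V$ by a bar, and define layers in $V$ as in $\g$.

Suppose $p=2$. We identify $V$ with $E^2\oplus E^2$ by $a\partial+\beta\mapsto(a,\partial\beta)$. Then
\[
\nu(a,e)=\min\{v(a)-1,\,v(e)+1\}.
\]
The odd layers of $\g$ map isomorphically onto those of $V$, and each even layer $i$ of $\g$ is represented by $kt^i\subseteq E^2$. The bracket of two elements of $\g$ depends only on their images in $V$:
\begin{equation}\label{bracket}
[(a,e),(a',e')]=ae'+a'e\in E^2.
\end{equation}
Writing $u=u_g$, we find from \eqref{action} that
\begin{equation}\label{actionV}
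g.(a,e)=\big(u^{-2}g(a),\ u^2g(e)+u^{-4}(\partial u)^2g(a)\big).
\end{equation}
For $b\in E$, define an $F$-linear operator on $V$ by $\tau_b(a,e):=(b^2a,\ b^2e+(\partial b)^2a)$.

\begin{lem}\label{second order}
Suppose $p=2$, $\n$ is a scale, and $c_j\in\Nott$ satisfy $\lim t^{-n_j}\sigma(c_j)=b\in E$. Then $D(c_j)-n_j\to\infty$, and $c_j-1=t^{2n_j}(\tau_b+o(1))$ on $V$.
\end{lem}
\begin{proof}
The first assertion follows from \eqref{depth2}. Since $(c_j-1)(w^2)=((c_j-1)w)^2$ for $w\in E$, the operator $c_j-1$ has order at least $2D(c_j)$ on $E^2$. For $u=u_{c_j}$, we have $u^{\pm2}=1+t^{2n_j}(b^2+o(1))$ and $(\partial u)^2=t^{2n_j}((\partial b)^2+o(1))$. Now apply \eqref{actionV}.
\end{proof}

\begin{lem}\label{virtual}
Suppose the subspace $Y\subseteq\D$ is invariant under an open subgroup of $\Nott$. Then $[\g,Y]\subseteq Y$. If $Y\subseteq\g$, then also
\begin{enumerate}
\item $Y=0$ or $Y=\g$ when $p$ is odd,
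\item $\tau_t\ol{Y}\subseteq\ol{Y}$ when $p=2$, and
\item $Y$ does not have codimension one in $\g$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $\xi\in\g$ and a scale $\n$, and define $h_j$ for most $j$ by $\sigma(h_j)=t^{n_j}\xi$. Most $h_j$ preserve $Y$. For $\eta\in Y$, Lemma \ref{calculus}(4) gives $[\xi,\eta]=\lim t^{-n_j}(h_j.\eta-\eta)\in Y$. When $p=2$, the choice $\xi=t$ gives (2) in the same way, by Lemma \ref{second order}.

For (1), the additive group generated by $[\g,Y]$ is an ideal of the simple $E^p$-algebra $\g$. It lies in $Y$ and is non-zero if $Y$ is.

For odd $p$, (3) follows from (1). Suppose $p=2$ and $Y$ has codimension one. Then $Y\not\subseteq E^2$, so $Y\supseteq[\g,Y]=E^2$ by \eqref{bracket}. Since $\dim_FV=4$, we have $\dim_F\ol{Y}=3$. On the other hand, $\tau_t^2=t^4$ is not a square in $F$, so $\ol{Y}$ is a vector space over the quadratic extension $F[\tau_t]$ of $F$. This is absurd.
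\end{proof}

\subsection{Spanning limits}
Condition (A) forces some limit to be large.

\begin{thm}\label{spanning}
If $H\sleq\Nott$ is infinite and closed and satisfies (A), then $FX_\n=\g$ for some scale $\n$.
\end{thm}
\begin{proof}
For odd $p$, combine \eqref{nonzero} with Lemmas \ref{limits}(1) and \ref{virtual}(1). Assume from now on that $p=2$.

\begin{claim}
There is $g\in H\setminus\{1\}$ with $v(\beta_g)<D(g)$.
\end{claim}
\noindent Suppose not. By \eqref{depth2}, $\nu(\sigma(h))=v(a_h)-1$ for all $h\in H\setminus\{1\}$. The limit in \eqref{nonzero} then has image $(a,e)\in V$ with $a\neq0$. By (A) and Lemma \ref{virtual}(2), the image of $FX_\n$ also contains $(t^2a,t^2e+a)$. The bracket of these two vectors is $a^2\neq0$. So $[X_\n,X_\n]\neq0$, and $X_{2\n}$ contains a non-zero $b\in E^2$. Say $b=\lim t^{-2n_j}\sigma(c_j)$ with $c_j\in H$. Then $v(\beta_{c_j})=2n_j+v(b)$ for most $j$, while $D(c_j)-2n_j\to\infty$ by Lemma \ref{second order}. This contradiction proves the claim.

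\smallskip
We next square $g$ repeatedly. Write $g(t)=t+f$ and put
\[
D:=D(g),\quad \beta:=\beta_g,\quad u:=u_g,\quad m:=v(\partial f)=2v(\beta),\quad \kappa:=\partial u/u.
\]
Thus $D\sleq m<2D$ and $v(\kappa)\sgeq m/2-1$. Let primes denote the corresponding quantities for $g^2$. By \eqref{taylor},
\[
f'=f+g(f)=f\partial f+O(3D+1),\qquad u'=u\,g(u)=1+\beta^2+O(m/2+D).
\]
So $D'=D+m$ and $m'=2m<2D'$. Since $\partial\kappa=\kappa^2$, we also have
\[
\kappa'=\kappa+u^2g(\kappa)=\beta^2g(\kappa)+f\kappa^2+O(v(\kappa)+2D).
\]
Each term on the right has valuation at least $v(\kappa)+m$. Therefore squaring increases $D$, preserves both $m-D$ and the inequality $m<2D$, and does not decrease $v(\kappa)-D$.

Let $g_j:=g^{2^j}$, with $g_j(t)=t+f_j$ and $u_j:=u_{g_j}$. Choose a new scale $\n$ with $0\sleq D(g_j)-n_j<4$. Put
\[
s_j:=(u_j+t\partial u_j)^{-1}\in E^2\quad\text{and}\quad b_j:=s_j\,t\,\partial u_j,
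\]
so that $u_j^{-1}=s_j(1+b_j)^{-1}$ and $s_j\to1$. By the previous paragraph, the operators $\xi_j:=t^{-n_j}(f_j\partial+b_j)$ form a bounded sequence in $\D$, and their limit $\xi=f_\infty\partial+b_\infty$ satisfies $\partial f_\infty\neq0$. For a constant $C$,
\begin{equation}\label{factor}
\rho(g_j)=s_j(1+A_j),\qquad A_j=t^{n_j}\xi_j+O(2n_j-C).
\end{equation}
For $y\in H$, the operator $\rho(yg_jy^{-1})$ has a factorization of the same kind, with limit $\chi(y)\,y.\xi$ in place of $\xi$.

Take $y,y'\in H$, and let $s(1+A)$ and $s'(1+A')$ be the factorizations for $h:=yg_jy^{-1}$ and $h':=y'g_jy'^{-1}$. Then
\[
\rho(h)\rho(h')-\rho(h')\rho(h)=ss'[A,A']+s[A,s'](1+A')-s'[A',s](1+A).
\]
The square $s'$ commutes with $\D$, so \eqref{factor} shows $[A,s']=O(2n_j-C+v(s'-1))$. The term $[A',s]$ is bounded in the same way. Since $s,s'\to1$, equation \eqref{comm} and Lemma \ref{calculus}(1) give
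\[
\chi(y)\chi(y')\,[y.\xi,\,y'.\xi]=\lim t^{-2n_j}\sigma([h,h'])\in X_{2\n}.
\]
Hence $FX_{2\n}\supseteq[Y,Y]$, where $Y\subseteq\D$ is the span of $H.\xi$. By (A) and Lemma \ref{virtual}, $[\g,Y]\subseteq Y$.

For $a\in E^2$ and $w\in E$, we have
\[
[\xi,\,a\partial+w]=(a\,\partial f_\infty)\partial+f_\infty\partial w+a\,\partial b_\infty.
\]
Thus $[\xi,E]=f_\infty E^2$ and $[\partial,f_\infty E^2]=E^2$. As $f_\infty\notin E^2$, these two sets add up to $E$. Letting $a$ vary, we see that $[\xi,\g]+E^2=\g$. It follows first that $Y\supseteq\g$, and then that $[Y,Y]$ spans $\g$. The scale $2\n$ is as required.
\end{proof}

\section{Open subgroups}
We now pass from a limit which spans $\g$ to one which covers many layers. This requires multiplying by scalars, and condition (B) is what makes that possible.

Let $H\sleq\Nott$ be closed. Call a tuple $(r_1,\dots,r_d)$ in $F$ \emph{realizable} if for every $\ell$ there are $b\in F^\times$ and $z_1,\dots,z_d\in\Fp[H]$ such that
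\[
z_i=br_i+O(v(b)+\ell)\quad\text{as operators on }V.
\]

\begin{lem}\label{scalars}
If $H$ is infinite and satisfies (A) and (B), then every finite tuple in $F$ is realizable.
\end{lem}
\begin{proof}
Let $R$ be the set of $r\in F$ for which $(1,r)$ is realizable. Multiplying in $\Fp[H]$ shows that if $(r_i)_i$ and $(r'_l)_l$ are realizable, then so is $(r_ir'_l)_{i,l}$. Consequently every finite tuple in $R$ is realizable, and $R$ is closed under products and sums. Replacing $b$ by $br$ shows that $R$ is closed under inverses. Since $\ell$ is arbitrary, $R$ is closed in $F$, and conjugating the $z_i$ by elements of $H$ shows that $R$ is $H$-invariant. The $p^2$-th roots of the elements of $R$ thus form an $H$-invariant closed subfield of $E$. By (B), it is enough to show $R\not\subseteq F^p$.

Let $\n$ be given by Theorem \ref{spanning} and put $X:=X_\n$.

Suppose $p$ is odd. Take the polynomial of Fact \ref{central} for $\operatorname{End}_{E^p}(\g)$. By multilinearity, it is non-zero on some tuple of products of operators $\ad\xi$. Replacing each variable by a product of new variables, we obtain a multilinear polynomial $P$ over $\Fp$ such that
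\[
\pi(\xi_1,\dots,\xi_d):=P(\ad\xi_1,\dots,\ad\xi_d)
\]
is a non-zero $E^p$-multilinear map $\g^d\to E^p$. Since $FX=\g$, the values of $\pi$ on $X^d$ span $E^p$ over $F$. There are therefore two non-zero values $\pi_1,\pi_2$ on $X^d$ with $\pi_2/\pi_1\notin F$. If $\xi_i=\lim t^{-n_j}\sigma(h_{i,j})$ with $h_{i,j}\in H$, then Lemma \ref{calculus}(4) gives
\[
P(h_{1,j}-1,\dots,h_{d,j}-1)^p=t^{pdn_j}\big(\pi(\xi_1,\dots,\xi_d)^p+o(1)\big)
\]
on $V$. So $(\pi_1^p,\pi_2^p)$ is realizable, and $(\pi_2/\pi_1)^p\in R\setminus F^p$.

Suppose $p=2$. The brackets of elements of $X$ span $E^2$ over $F$, so $X_{2\n}$ contains non-zero $b_1,b_2\in E^2$ with $b_2/b_1\notin F$. The operator $\tau_{b_i}$ is multiplication by $b_i^2\in F$. By Lemma \ref{second order}, $(b_1^2,b_2^2)$ is realizable, and $(b_2/b_1)^2\in R\setminus F^2$.
\end{proof}

\begin{lem}\label{windows}
If $H$ is infinite and satisfies (A) and (B), then $H$ covers arbitrarily long runs of consecutive layers.
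\end{lem}
\begin{proof}
Again let $\n$ be given by Theorem \ref{spanning} and put $X:=X_\n$. By Lemma \ref{limits}(3), it suffices to find such runs for $X$.

Choose $\xi_1,\dots,\xi_d\in X$ whose images form a basis of $V$. Given $M$, take a finite set of representatives $\eta$ for the classes in layers $1,\dots,M$ of $V$, and write $\eta=\sum_ir_{\eta,i}\ol{\xi_i}$ with $r_{\eta,i}\in F$. By Lemma \ref{scalars}, we may realize all the $r_{\eta,i}$ by elements $z_{\eta,i}\in\Fp[H]$, with a common $b$ and with $\ell$ as large as we please. By \eqref{twist}, the element $\sum_i(z_{\eta,i})_\n\xi_i$ of $X$ then has image $b\eta+O(v(b)+M+1)$. So $\ol{X}$ covers the $M$ consecutive layers $v(b)+1,\dots,v(b)+M$ of $V$. For odd $p$, we are done.

Suppose $p=2$. We show that $X$ covers all sufficiently large layers of $\g$. As $X_{2\n}$ contains a non-zero square, Lemma \ref{second order} provides $c\in H$ and $b\in F^\times$, with $m:=v(b)>0$, such that $c-1=b+O(m+1)$ on $V$ and $c-1=O(m)$ on $E^2$. The same estimates hold for $T:=(c-1)_\n$, and $T=O(0)$ on $\g$.

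Choose finitely many elements of $X$ whose images represent the non-zero classes in $m$ consecutive layers of $V$. Fix $C\sgeq m$ so that each of them satisfies
\begin{equation}\label{lag}
\nu(\xi)\sgeq\nu(\ol{\xi})-C.
\end{equation}
The operator $T$ preserves \eqref{lag}. Indeed, write $\xi=\xi'+\zeta$ with $\nu(\xi')=\nu(\ol\xi)$ and $\zeta\in E^2$, so that $v(\zeta)\sgeq\nu(\ol\xi)-C$. Then $T\xi'$ and $T\zeta$ both have valuation at least $\nu(\ol\xi)+m-C=\nu(\ol{T\xi})-C$. Applying powers of $T$, we find that every non-zero class in every large layer of $V$ is represented by some $\xi\in X$ satisfying \eqref{lag}.

We treat the even layers of $\g$ first. Fix an odd $l$ and $\eta\in X$ with $\ol\eta=(t^{l+1},0)+O(l+1)$. By the definition of $X$ and Lemma \ref{calculus}(4), there are $h\in H$ and a multiple $n$ of $4$ such that
\[
h-1=t^n\ad\eta+O(n+l+2C+1)\quad\text{on }\g.
\]
For large odd $i$ and $\alpha\in k^\times$, take $\xi\in X$ satisfying \eqref{lag} with $\ol\xi=(0,\alpha t^{i-1})+O(i+1)$. Put $w:=n+l+i$. By \eqref{bracket}, $t^n[\eta,\xi]$ is a square with leading term $\alpha t^w$, and
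\begin{equation}\label{pure}
(h-1)_\n\,\xi=t^n[\eta,\xi]+O(w+C+1)
\end{equation}
belongs to $X$. Thus $X$ covers every large even layer $w$.

Finally, let $i$ be large and odd, and take a non-zero class in layer $i$ of $\g$. There is $\xi'+\zeta\in X$ with $\xi'$ in this class, $\zeta\in E^2$, and $v(\zeta)\sgeq i-C$. Subtracting elements \eqref{pure} with $i-C\sleq w<i$, we remove one by one the terms of $\zeta$ of degree less than $i$. The errors introduced are $O(i+1)$, and the remaining square has even valuation, so it too is $O(i+1)$. The result is an element of $X$ in the given class.
\end{proof}

\begin{thm}\label{criterion}
An infinite closed subgroup $H$ of $\Nott$ is open if and only if it satisfies (A) and (B).
\end{thm}
\begin{proof}
An open subgroup satisfies (A) trivially and (B) by Lemma \ref{special}.

Suppose $H$ satisfies (A) and (B) and is not open. Then infinitely many layers are not covered by $H$. Take the first uncovered layer after a long run given by Lemma \ref{windows}. In this way we find $m_j\to\infty$ such that $H$ covers the layers $m_j-j,\dots,m_j-1$ but not layer $m_j$. Choose a scale with $0\sleq m_j-n_j<p^2$, and let $i$ be the value of $m_j-n_j$ for most $j$. By Lemma \ref{limits}(3), $X:=X_\n$ covers every layer below $i$ and does not cover layer $i$. That is,
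\[
X+\g_i=\g\quad\text{and}\quad X+\g_{i+1}\neq\g.
\]

Let $\varphi:\g\to\Fp$ be a non-zero homomorphism vanishing on $X+\g_{i+1}$. It is continuous, as its kernel is open. For $g\in H$, the operator $g_\n-1$ maps $X$ into $X$ and $\g_i$ into $\g_{i+1}$, so $\varphi\circ g_\n=\varphi$. Since $g_\n=\chi(g)g$ with $\chi(g)\in F^\times$, the subspace
\[
Y:=\{\xi\in\g\;|\;\varphi(F\xi)=0\}
\]
is $H$-invariant. The local field $F$ is its own Pontryagin dual, so $\varphi=\psi\circ\lambda$ for a non-zero homomorphism $\psi:F\to\Fp$ and a non-zero $F$-linear functional $\lambda$ on $\g$. Hence $Y=\ker\lambda$ has codimension one in $\g$. In view of (A), this contradicts Lemma \ref{virtual}(3).
\end{proof}

\begin{rmk}
Both obstructions occur among the index-subgroups studied by Barnea and Klopsch \cite{BK03}. For $d\sgeq2$, the subgroup $\{g\in\Nott\;|\;g(t)\in tk[[t^d]]\}$ preserves the special subfield $k((t^d))$ if $p\nmid d$. If $p$ is odd and $p\mid d$, it preserves the proper subspace $E^pt\partial$ of $\g$.
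\end{rmk}

\section{The almost sure generation of an open subgroup}
Theorems \ref{generic} and \ref{criterion} apply whenever one generator has infinite order.

\begin{thm}\label{prescribed}
If $x\in\Nott$ has infinite order, then the set of $y\in\Nott$ for which $\ol{\langle x,y\rangle}$ is open is itself open, dense, and co-null.
\end{thm}
\begin{proof}
The group $\ol{\langle x,y\rangle}$ is infinite, so the set is co-null by Theorems \ref{generic} and \ref{criterion}. A co-null set is dense. If $H=\ol{\langle x,y\rangle}$ is open, then so is the Frattini subgroup $\Phi(H)$, because $H$ is a finitely generated pro-$p$ group. Every $y'\in y\Phi(H)$ satisfies $\ol{\langle x,y'\rangle}=H$, so the set is open.
\end{proof}

It remains to discard the elements of finite order. We include the short argument so as to cover every $k$.

\begin{lem}\label{torsion}
The elements of finite order form a null subset of $\Nott$.
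\end{lem}
\begin{proof}
Suppose $x\neq1$ has finite order $m$, necessarily a power of $p$. The fixed field $K$ of $x$ is closed and $E/K$ is a finite Galois extension, so $K$ is special. Each $K$ arises from finitely many $x$. By Lemma \ref{special}, the elements of finite order fall into countably many conjugacy classes.

Since $(x-1)^m=0$ on $M_n$, the element $x$ has at least $q^{n/m}$ fixed points in $M_n$. Its centralizers in the quotients $\Nott/N_{2n}$ thus have unbounded order, and its conjugacy class is null by Fact \ref{centralizer}.
\end{proof}

Shalev's problem now has a positive solution.

\begin{thm}
Two independent Haar random elements of the Nottingham group over a finite field generate an open subgroup with probability one.
\end{thm}
\begin{proof}
The set of pairs generating an open subgroup is open in $\Nott\times\Nott$, by the Frattini argument used in Theorem \ref{prescribed}. By that theorem and Lemma \ref{torsion}, its fibre over almost every $x$ is co-null. Fubini's theorem finishes the proof.
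\end{proof}

The \emph{probabilistic virtual rank} of a profinite group is the least number of random elements which almost surely generate an open subgroup \cite{KVV26}. By \eqref{Mn}, no open subgroup of $\Nott$ is procyclic, so one element does not suffice.

\begin{cor}
The Nottingham group over any finite field has probabilistic virtual rank $2$.
\end{cor}

\begin{thebibliography}{10}

\bibitem{BK03}
Y.~Barnea and B.~Klopsch, \emph{Index-subgroups of the Nottingham group}, Adv. Math. \textbf{180} (2003), 187--221.

\bibitem{BL04}
Y.~Barnea and M.~Larsen, \emph{Random generation in semisimple algebraic groups over local fields}, J. Algebra \textbf{271} (2004), 1--10.

\bibitem{C97}
R.~Camina, \emph{Subgroups of the Nottingham group}, J. Algebra \textbf{196} (1997), 101--113.

\bibitem{KVV26}
B.~Klopsch, M.~Vannacci, and D.~Veronelli, \emph{Profinite groups of finite probabilistic virtual rank and automorphism orbit thinness}, preprint (2026), arXiv:2612.11405.

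\bibitem{P98}
R.~Pink, \emph{Compact subgroups of linear algebraic groups}, J. Algebra \textbf{206} (1998), 438--504.

\bibitem{R73}
Yu.~P. Razmyslov, \emph{On a problem of Kaplansky}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{37} (1973), 483--501.

\bibitem{Sh00}
A.~Shalev, \emph{Lie methods in the theory of pro-$p$ groups}, New horizons in pro-$p$ groups, Progr. Math., vol. 184, Birkh\"auser, Boston, 2000, pp.~1--54.

\bibitem{SF88}
H.~Strade and R.~Farnsteiner, \emph{Modular Lie algebras and their representations}, Marcel Dekker, New York, 1988.

\bibitem{Sz05}
B.~Szegedy, \emph{Almost all finitely generated subgroups of the Nottingham group are free}, Bull. London Math. Soc. \textbf{37} (2005), 75--79.

\bibitem{W16}
P.~Wesolek, \emph{Conjugacy class conditions in locally compact second countable groups}, Proc. Amer. Math. Soc. \textbf{144} (2016), 399--409, arXiv:1310.1561.

\end{thebibliography}
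\end{document}
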